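\documentclass[reqno]{amsart}
\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{assumptions}{Assumptions}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\ld}{ld}
\newcommand{\B}{\mathbb B}
\newcommand{\G}{\mathbb G}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Ll}{\mathcal L}
\newcommand{\Pp}{\mathcal P}
\newcommand{\Ss}{\mathcal S}
\newcommand{\Tt}{\mathcal T}
\newcommand{\Uu}{\mathcal U}
\newcommand{\one}{\mathbf 1}
\newcommand{\lb}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\hn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title[A.C. spectrum on Bethe strips of arbitrary width]{Absolutely Continuous Spectrum on Bethe Strips of Arbitrary Width}
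\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study random Schr\"odinger operators $H_\lb=\Delta\otimes1+1\otimes A+\lb\mathcal V$ on the strip of width $m$ over a Bethe lattice $\B$. Klein and Sadel proved that the spectrum is purely absolutely continuous inside the intersection of the free bands, below a disorder threshold that depends on $m$. We obtain a threshold that is independent of the width, assuming only a second moment, and extend their theorem to $m=\infty$. For finite widths, under a higher moment condition, we reach the optimal energy interval with an explicit threshold independent of $m$. Finally, we prove that the \emph{whole} spectrum of the Anderson model on $\B\times\ZZ^d$ is purely absolutely continuous at small disorder, for every connectivity $K\ge2$, every $d$, and every bounded single site distribution.
\end{abstract}

\maketitle

\section{Introduction}

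Let $\B$ be the Bethe lattice of connectivity $K\ge2$, the tree in which every vertex has $K+1$ neighbors. Let $d(x,y)$ be its distance and $\Delta$ its adjacency operator, so $\sigma(\Delta)=[-2\sqrt K,2\sqrt K]$. On $\ell^2(\B,\CC^m)$ we consider
\begin{equation}
H=H_\lb=\Delta\otimes1+1\otimes A+\lb\mathcal V,\qquad \mathcal V=\bigoplus_{x\in\B}V(x),
\end{equation}
where $A$ is a fixed symmetric matrix and the $V(x)$ are independent copies of a random symmetric matrix $V$. We allow $m=\infty$, with $\CC^\infty=\ell^2(\mathbb N)$.

If $A$ is the adjacency matrix of a graph $\G$ and $V$ is diagonal with independent identically distributed (i.i.d.) entries, then $H_\lb$ is the Anderson model on $\B\times\G$. If $A=0$ and $V$ is a GOE matrix, it is the Wegner $m$-orbital model.

For $m=1$, Klein \cite{K} proved that the spectrum is purely absolutely continuous in compact subintervals of $(-2\sqrt K,2\sqrt K)$ at small disorder; see \cite{ASW,FHS,JL} for other approaches. For potentials with a regular density, Aizenman and Warzel \cite{AW1,AW2} found absolutely continuous spectrum beyond this interval, and Drogin and Smart \cite{DS} proved purity in compact subintervals of $(-K-1,K+1)$. Outside $[-K-1,K+1]$ there is localization \cite{A}. Recent preprints treat a hyperbolic lattice \cite{BO} and an energy interval on $\ZZ^d$ with uniformly distributed potential \cite{O}; we do not use them.

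On the strip, Froese, Halasan and Hasler \cite{FHH} treated $K=m=2$. Klein and Sadel \cite{KS} treated all $K$, all finite $m$, and all distributions with finite moments of every order. In our normalization (they use $\frac12\Delta$), they proved purity at small disorder in compact subintervals of
\[
I_{A,K}=\{E\in\RR:\ \|A-E\|<2\sqrt K\}.
\]
Sadel \cite{Sa} extended this to other trees. For GOE potentials Shamis \cite{Sh} proved the presence of absolutely continuous spectrum beyond the free spectrum. The fixed point analysis of \cite{KS} uses about $m^2/2$ derivatives, and gives no control of the threshold as $m$ grows. In this article we remove the dependence on the width.

We measure a random matrix by its action on one nonrandom vector at a time:
\[
\hn{V}_q=\sup\big\{(\E\|Vv\|^q)^{1/q}:\ \|v\|=1,\ v\text{ finitely supported}\big\},\qquad q\ge2 .
\]
For the Anderson model $\hn V_q$ is the $L^q$ norm of one diagonal entry, whatever $m$ is.

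\begin{assumptions} Throughout the article:
\begin{enumerate}
\item[(I)] $K\ge2$, and $A$ is bounded, real and symmetric.
\item[(II)] $V$ is real and symmetric, and $\hn V_2<\infty$. If $m=\infty$, then $V$ is almost surely essentially self-adjoint on the finitely supported vectors (as it is when bounded or diagonal).
\end{enumerate}
\end{assumptions}

No regularity of the distribution is required. Intervals always have positive length.

\begin{theorem}\label{main}
For every $\delta>0$ there is $\ve=\ve(K,\delta)>0$ with the following property. Let $1\le m\le\infty$, and let $I\subset I_{A,K}$ be a compact interval at distance at least $\delta$ from the endpoints of $I_{A,K}$. If $|\lb|\,\hn V_2\le\ve$, then with probability one $I\subset\sigma(H_\lb)$ and the spectrum of $H_\lb$ in $I$ is purely absolutely continuous.
\end{theorem}

This contains \cite[Theorem 1.1]{KS}. It applies to the Anderson model on $\B\times\G$ for every finite or infinite graph with $\|A\|<2\sqrt K$. For finite widths we can pass to the larger interval
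\[
J_{A,K}=\{E\in\RR:\ \|A-E\|<K+1\}.
\]

\begin{theorem}\label{sharp}
Let $0<\ve<\min\{\delta,(\sqrt K-1)^2\}$. There is $q=q(K,\delta,\ve)<\infty$ with the following property. Let $m<\infty$, and let $I\subset J_{A,K}$ be a compact interval at distance at least $\delta$ from the endpoints of $J_{A,K}$. If $|\lb|\,\hn V_q\le\ve$, then with probability one $H_\lb$ has no singular spectrum in $I$.
\end{theorem}

The interval $J_{A,K}$ cannot be enlarged, and the statement fails for $\ve>\delta$. To see this, take $\lb V(x)=(t+\gamma\xi_x)1$ with standard Gaussian $\xi_x$. Then $H_\lb$ is a direct sum of scalar Anderson models, one for each eigenvalue $a$ of $A$. As $\gamma\downarrow0$, such a summand has dense point spectrum in $|E-a-t|>K+1+o(1)$ \cite{A,DS}. Now take $t=0$ for the first claim, and $\delta<|t|<\ve$ with the appropriate sign for the second.

For the Anderson model we remove all restrictions on the energy, even at infinite width, and even when $J_{A,K}$ is empty.

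\begin{theorem}\label{whole}
Let $\G=\ZZ^d$, or more generally a Cayley graph of a finitely generated residually finite group. Let $H_\lb$ be the Anderson model on $\B\times\G$ with any compactly supported single site distribution. There is $\lb_0>0$ such that for $|\lb|\le\lb_0$ the whole spectrum of $H_\lb$ is purely absolutely continuous with probability one. For the tori $\G=(\ZZ/N\ZZ)^d$, $N\ge3$, one can take $\lb_0$ independent of $N$.
\end{theorem}

We note two consequences of Theorem~\ref{sharp}. The constant in the first one appears, for $m=1$, in \cite{AW1}.

\begin{cor}\label{cor1}
Let $m<\infty$. If $a\le A+\lb V\le b$ almost surely, where $a,b\in\RR$ and $b-a<(\sqrt K-1)^2$, then the whole spectrum of $H_\lb$ is almost surely purely absolutely continuous.
\end{cor}

\begin{cor}\label{cor2}
Consider the Wegner model, with diagonal entries of variance one. For every compact interval $I\subset(-K-1,K+1)$ there is $c=c(K,I)>0$ such that, for all $m<\infty$ and $|\lb|\le c/\sqrt m$, there is almost surely no singular spectrum in $I$.
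\end{cor}

Two natural statements are not proved here: Theorem~\ref{sharp} for $m=\infty$, and a version of Theorem~\ref{whole} for arbitrary $A$ and arbitrary matrix potentials with $\|V\|\le1$, with $\lb_0$ depending only on $K$.

The theorems follow from bounds on the matrix Green's function $G(x,x;z)=\delta_x^*(H_\lb-z)^{-1}\delta_x$, where $\delta_x:\CC^m\to\ell^2(\B,\CC^m)$ is the inclusion at $x$. We fix an origin $0\in\B$ and write $G=G(0,0;z)$.

\begin{theorem}\label{green}
The following bounds hold for $z=E+i\eta$ with $0<\eta\le1$.
\begin{enumerate}
\item[(i)] In the setting of Theorem~\ref{main}, for $E\in I$ and finitely supported unit vectors $v$,
\[
\E|\langle v,Gv\rangle|^{K+1}+\E\,(\im\langle v,Gv\rangle)^{-1}\le C(K,\delta).
\]
\item[(ii)] In the setting of Theorem~\ref{sharp}, $\sup_{E\in I,\eta}\E\|\im G\|^p<\infty$ for some $p>1$.
\item[(iii)] Consider the Anderson model on $\B\times\G$, where $\G$ is a vertex transitive graph with $m<\infty$ vertices and degree at most $d_0$. Let the single site variables have mean $0$, variance $1$ and modulus at most $v_0$. Given $c_0>0$, there are $\lb_0>0$ and $p>1$, depending only on $K,d_0,v_0,c_0$, such that
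\[
\tfrac1m\E\Tr(\im G)^p\le C(K,d_0,v_0,c_0,\lb)
\]
whenever $0<|\lb|\le\lb_0$ and at least $c_0m$ eigenvalues of $A$ lie within distance $s_0=K^{2/3}+K^{1/3}$ of $E$.
\end{enumerate}
\end{theorem}

For (i) we use the quantity $(\Gamma-g)^*(\im\Gamma)^{-1}(\Gamma-g)$ from the geometric approach of \cite{FHS,FHH}, where $\Gamma$ and $g$ are the perturbed and the free forward Green's matrices. We take its expectation before taking the norm, and gain a contraction over two generations. For (ii) and (iii) we show that $(\im G)^{1/2}$ has a single typical size $\kappa=\kappa(z)$, which may be very small. We then prove
\[
\|(\im G)^{1/2}\|_{L^\alpha}\le C\kappa,\qquad \|(\im G)^{1/2}\|_{L^q}\le C\kappa^{-1},\qquad \tfrac1\alpha+\tfrac1q<1,
\]
and $\kappa$ cancels in H\"older's inequality. The first bound expresses that a resonance is felt at many other sites, the mechanism discovered in \cite{AW2}.

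Section~\ref{sec-rec} collects the basic identities, and Section~\ref{sec-stab} proves part (i). Section~\ref{sec-har} contains a Harnack inequality valid at any disorder. It is used for part (ii) in Section~\ref{sec-fin} and for part (iii) in Section~\ref{sec-and}. The spectral statements are derived in Section~\ref{sec-proofs}.

\section{The recursion for the matrix Green's function}\label{sec-rec}

Unless stated otherwise, $m<\infty$ and $z=E+i\eta$ with $0<\eta\le1$. We write $U(x)=A+\lb V(x)$ and $\tau=\frac1m\Tr$.

Root $\B$ at $0$. Let $\Gamma_x$ be the Green's matrix at $x$ of the restriction of $H$ to $x$ and its descendants. Thus $\Gamma_0=G$. The $\Gamma_x$ with $x\ne0$ have a common distribution, and those belonging to disjoint subtrees are independent. With sums running over the children $y$ of $x$, the Schur complement formula gives
\begin{equation}\label{rec}
\Gamma_x^{-1}=U(x)-z-\sum_y\Gamma_y,\qquad
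Y_x:=\im\Gamma_x=\Gamma_xS_x\Gamma_x^*,\qquad S_x:=\eta+\sum_yY_y .
\end{equation}
The matrix $\Gamma_x$ is complex symmetric, and $Y_x$ is real and positive definite. We drop the index for a generic $x\neq0$.

For positive definite matrices $B,B_j$ we have the elementary facts
\begin{gather}
\pm\im M\ge B\quad\Longrightarrow\quad\|B^{1/2}M^{-1}B^{1/2}\|\le1,\label{inv}\\
\Big\|\Big(\sum_jB_j\Big)^{-1/2}\sum_jv_j\Big\|^2\le\sum_j\|B_j^{-1/2}v_j\|^2 .\label{cs}
\end{gather}
From \eqref{rec} and $S_x\ge Y_y$ we get
\begin{gather}
\|Y_x^{-1/2}\Gamma_xv\|=\|S_x^{-1/2}v\|,\label{YS}\\
\|Y_x^{-1/2}v\|\le\|S_x^{-1/2}(U(x)-z)v\|+\sum_y\|S_y^{-1/2}v\| .\label{Yinv}
\end{gather}
Put $\rho_x=\im G(x,x;z)$. By \eqref{inv}, for every neighbor $y$ of $0$,
\begin{equation}\label{GY}
|\langle v,Gv\rangle|\le\langle v,Y_y^{-1}v\rangle,\qquad\text{and in particular}\qquad\rho_0\le Y_y^{-1}.
\end{equation}
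The operator $X=\sqrt\eta\,(H-z)^{-1}$ satisfies
\begin{equation}\label{X}
\delta_x^*X^*X\delta_x=\rho_x,\qquad \|X(H-E)\|\le\|X(H-z)\|=\sqrt\eta .
\end{equation}

Conditioning shows that $\hn{MM'}_q\le\hn M_q\hn{M'}_q$ for independent random matrices. We also use the mass transport principle: if a random function $F\ge0$ on $\B\times\B$ has a distribution invariant under automorphisms, then $\E\sum_yF(0,y)=\E\sum_yF(y,0)$.

\section{A stability estimate independent of the width}\label{sec-stab}

Let $\|A-E\|\le2\sqrt K-\delta$. In this section $c,C>0$ depend only on $K$ and $\delta$, and $\hn\cdot=\hn\cdot_2$. For $\lb=0$ we have $\Gamma=g$, where $g=\frac1{2K}\big(A-z+\sqrt{(A-z)^2-4K}\big)$ is the root with positive imaginary part. It satisfies
\begin{equation}\label{g}
g^{-1}=A-z-Kg,\qquad\|g\|\le K^{-1/2},\qquad h:=\im g\ge c .
\end{equation}
Set
\[
D_x=\Gamma_x-g,\qquad N=\hn{Y^{-1/2}D},\qquad w=|\lb|\,\hn V .
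\]
Since $Y$ is real and $D^*=\overline D$, also $\hn{Y^{-1/2}D^*}=N$. By \eqref{inv},
\begin{equation}\label{quad}
\|\E(DM^{-1}D)\|\le N^2\quad\text{for every random $M$ with $\im M\ge Y$.}
\end{equation}

\begin{lemma}\label{lem-mean}
If $N\le1$, then $\hn{Y^{-1/2}}+\hn{Y^{-1/2}\Gamma}\le C$ and $\|\E D\|\le C(N^2+w)$.
\end{lemma}

\begin{proof}
We have $Y=h+\frac1{2i}(D-D^*)$. Hence $\hn{Y^{1/2}}^2\le1+\hn{Y^{1/2}}N$, so $\hn{Y^{1/2}}\le2$. The same identity gives $\hn{Y^{-1/2}h}\le2+N$, and the first claim follows.

By \eqref{rec} and \eqref{g}, $\Gamma_x^{-1}=g^{-1}-F$ with $F=\sum_yD_y-\lb V(x)$. Therefore $gFg=D_x-D_x\Gamma_x^{-1}D_x$. Taking expectations and using \eqref{quad}, we see that $B=g^{-1}\E D-K(\E D)g$ has norm at most $C(N^2+w)$. As $\im g^{-1}\le0$ and $\im g\ge c$, the formula
\[
\E D=i\int_0^\infty e^{-itg^{-1}}B\,e^{itKg}\,dt
\]
holds and gives the second claim.
\end{proof}

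\begin{lemma}\label{lem-gain}
If $N\le1$, then $N\le C_1(N^2+w)$, where $C_1=C_1(K,\delta)\ge1$.
\end{lemma}

\begin{proof}
Let $Q_x(u,v)=\|Y_x^{-1/2}(\Gamma_xv-u)\|$. Suppose that vectors $u_y$, indexed by the children of $x$, satisfy $\sum_yu_y=(A-z)u-v$. Then
\[
\Gamma_x^{-1}(\Gamma_xv-u)=\sum_y(\Gamma_yu-u_y)-\lb V(x)u .
\]
By \eqref{cs} and \eqref{YS}, for any child $y'$ of $x$,
\begin{equation}\label{Q}
Q_x(u,v)\le\Big(\sum_yQ_y(u_y,u)^2\Big)^{1/2}+|\lb|\,\|Y_{y'}^{-1/2}V(x)u\| .
\end{equation}

Fix $x\ne0$ and a unit vector $v$. Label the children of $x$ by $j$ and its grandchildren by $jk$, where $1\le j,k\le K$. Put
\[
\xi_{jk}=Y_{jk}^{-1/2}D_{jk}g^2v,\qquad a=-(\Gamma_{11}-g^*)^{-1}D_{11}g^2v .
\]
Then $\E\|\xi_{jk}\|^2\le N^2/K^2$. Since $\im(\Gamma_{11}-g^*)=Y_{11}+h$, \eqref{inv} gives $\|a\|\le C\|\xi_{11}\|$. Since $\Gamma_{11}-g^*=D_{11}+2ih$, we have
\[
2iha=-D_{11}g^2v+D_{11}(\Gamma_{11}-g^*)^{-1}D_{11}g^2v .
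\]
So $\|\E a\|\le C(N^2+w)$, by \eqref{quad} and Lemma~\ref{lem-mean}.

For $0<t\le1$ define
\[
u=gv,\qquad u_j=g^2v+tb_ja,\qquad u_{jk}=g^3v+tB_{jk}a,
\]
where $b_1=1$, $b_2=-1$, $B_{11}=g^*$, $B_{12}=A-z-g^*$, $B_{22}=z-A$, and all other coefficients vanish. By \eqref{g}, $\sum_ju_j=(A-z)u-v$ and $\sum_ku_{jk}=(A-z)u_j-u$.

Apply \eqref{Q} at $x$, and then at each $j$ with $y'=j2$. In each error term the three factors are independent, because $a$ depends only on the subtree of $11$. Hence
\begin{equation}\label{two}
\big(\E\|Y_x^{-1/2}D_xv\|^2\big)^{1/2}\le\Big(\sum_{j,k}\E\,Q_{jk}(u_{jk},u_j)^2\Big)^{1/2}+Cw .
\end{equation}
Here $Q_{jk}(u_{jk},u_j)=\|\xi_{jk}+tY_{jk}^{-1/2}(b_j\Gamma_{jk}-B_{jk})a\|$. For $jk=11$ this equals $(1-t)\|\xi_{11}\|$. For $jk\ne11$, $a$ is independent of $\Gamma_{jk}$, so in the cross term it may be replaced by $\E a$. The sum in \eqref{two} is therefore at most
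\[
(1-2tK^{-2}+Ct^2)N^2+CN(N^2+w).
\]
Fix $t$ so small that the first coefficient is less than one. Taking the supremum over $v$, we get $N\le(1-c)N+C(N^2+w)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{green}(i)]
Let $\ve=1/(8C_1^2)$, and first let $m<\infty$. For fixed $z$, $\Gamma_x$ is continuous in $\lb$ by strong resolvent convergence. By \eqref{YS},
\[
\|Y_x^{-1/2}D_x\|=\|S_x^{-1/2}Fg\|\le\eta^{-1/2}\big(2K/\eta+|\lb|\,\|V(x)\|\big).
\]
So $N$ is continuous in $\lb$, by dominated convergence. It vanishes at $\lb=0$, and by Lemma~\ref{lem-gain} it cannot equal $1/(2C_1)$ while $w\le\ve$. Thus $N\le1$ and $\hn{Y^{-1/2}}\le C$ for $w\le\ve$.

Multiplying \eqref{GY} over the $K+1$ independent neighbors of $0$ bounds the first expectation in (i). The second is at most $\E\|Y_0^{-1/2}v\|^2$, which is bounded by \eqref{Yinv}.

If $m=\infty$, compress $A$ and the $V(x)$ to the first $n$ coordinates. This increases neither $\|A-E\|$ nor $\hn V$. The resulting operators converge to $H$ on the vectors with finitely many nonzero coordinates, which form a common core. Hence they converge in the strong resolvent sense, and Fatou's lemma finishes the proof.
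\end{proof}

\section{A Harnack inequality}\label{sec-har}

In this section we consider any family of models and spectral parameters for which $K$ is fixed and $\E\tau(U(0)-E)^2$ is bounded. The width is finite but may vary.

For random matrices $B,B'\ge0$ we write $B\preceq B'$ if
\[
\E\,\tau\,\one_{(0,\infty)}(B-tB')\to0\quad\text{as }t\to\infty,\text{ uniformly over the family.}
\]
We write $B\asymp B'$ if also $B'\preceq B$. The number of positive eigenvalues is subadditive and does not increase under $B\mapsto M^*BM$. Hence $\preceq$ is transitive and is preserved by sums and by such congruences.

Put $\ld B=\frac1m\E\log|\det B|$. Markov's inequality, applied to the eigenvalues of $\log(B^{-1/2}B'B^{-1/2})$, shows that
\begin{equation}\label{markov}
0<B\le B',\quad\ld B'-\ld B\le C\quad\Longrightarrow\quad B\asymp B' .
\end{equation}
All logarithms below are integrable, since $\|\Gamma_x\|\le1/\eta$ and $\|\Gamma_x^{-1}\|\le\|U(x)\|+C_z$.

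We need a matrix version of the Thouless formula for trees; see \cite{BBGSS,HM} for scalar versions. Let $\nu$ be the density of states measure, defined by $\E\tau G=\int(t-z)^{-1}d\nu(t)$. Label the neighbors of $0$ by $1,\dots,K+1$, and put
\[
\Gamma'=\Big(U(0)-z-\sum_{j\ge2}\Gamma_j\Big)^{-1}.
\]
This is an independent copy of $\Gamma_1$.

\begin{lemma}\label{thouless}
$(K-1)\ld G-(K+1)\ld\Gamma=2\int\log|t-z|\,d\nu(t)\le C$.
\end{lemma}

\begin{proof}
Here we allow all $\eta>0$. We have $G=(1-\Gamma'\Gamma_1)^{-1}\Gamma'$ and $G(1,1;z)=\Gamma_1(1-\Gamma'\Gamma_1)^{-1}$. With a dot denoting $d/dz$, the logarithmic derivatives of $\det G$ and of $\det G/\det\Gamma'$ are
\[
\Tr G+\sum_j\Tr G\dot\Gamma_j\qquad\text{and}\qquad\Tr G\dot\Gamma_1+\Tr G(1,1;z)\dot\Gamma' .
\]
By symmetry, all the terms containing a dot have the same expectation. They cancel in the $\eta$-derivative of $(K+1)(\ld G-\ld\Gamma)-2\ld G$, which is therefore $2\im\E\tau G$. So the two sides of the identity have the same $\eta$-derivative. Both are $2\log\eta+o(1)$ as $\eta\to\infty$, by dominated convergence.

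The upper bound is Jensen's inequality, as $\int|t-z|^2d\nu=K+1+\eta^2+\E\tau(U(0)-E)^2$.
\end{proof}

Write $B:B'=(B^{-1}+B'^{-1})^{-1}$. This operation is monotone, and its determinant is $\det B\det B'/\det(B+B')$. The next argument is related to the entropy method of \cite{BS2} and to the fluctuation bounds of \cite{ASW}.

\begin{prop}\label{harnack}
Let $Z,Z'$ be copies of $Y_1:Y_2$, independent of each other and of $H$. Then for all $x\in\B$,
\begin{equation}\label{har}
\rho_x\asymp Z\asymp Z',\qquad\eta\preceq Z,\qquad(U(0)-E)Z(U(0)-E)\preceq Z' .
\end{equation}
\end{prop}

\begin{proof}
Let $Z_k=Y_1:(\eta+Y_2+\dots+Y_{k+1})$ for $1\le k\le K$. The matrix $G(1,1;z)^{-1}=\Gamma_1^{-1}-\Gamma'$ has imaginary part $-(S_1+\im\Gamma')$. By \eqref{cs} and \eqref{YS},
\[
\langle v,\rho_1^{-1}v\rangle=\|(S_1+\im\Gamma')^{-1/2}(\Gamma_1^{-1}v-\Gamma'v)\|^2\le\langle v,Z_K^{-1}v\rangle .
\]
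Thus $Y_1:Y_2\le Z_1\le\dots\le Z_K\le\rho_1$.

With $\phi_k=\ld(\eta+Y_1+\dots+Y_k)$ we have
\[
\ld Y=\phi_K+2\ld\Gamma,\quad\ld\rho_1=\phi_{K+1}+2\ld G,\quad\ld Z_k=\ld Y+\phi_k-\phi_{k+1}.
\]
Substitution shows that $(K-1)\ld G-(K+1)\ld\Gamma$ equals
\[
(\phi_1-\ld Y)+\sum_{k=1}^K(\ld Z_K-\ld Z_k)+\frac{K-1}2(\ld\rho_1-\ld Z_K).
\]
Every bracket is nonnegative, so each is bounded by Lemma~\ref{thouless}. Moreover, replacing one $Y_j$ by $\eta+Y_j$ in $Y_1:Y_2$ raises $\ld$ by at most $\phi_1-\ld Y$. Now \eqref{markov} gives
\[
\rho_1\asymp Y_1:Y_2\asymp(\eta+Y_1):(\eta+Y_2)\ge\eta/2 .
\]

Since $K\ge2$, symmetry also gives $\rho_1\asymp Y_1:Y_3$. Hence $Y_1:Y_2\asymp Y_1:Y_3$, that is, one argument may be replaced by an independent copy. Doing this twice gives $Y_1:Y_2\asymp Z$, and the first two claims follow.

Finally, \eqref{X} applied to $(H-E)\delta_0v$ yields
\[
(U(0)-E)\rho_0(U(0)-E)\le(K+2)\Big(\eta+\sum_j\rho_j\Big),
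\]
which gives the third claim.
\end{proof}

\section{The optimal interval for finite widths}\label{sec-fin}

We assume the hypotheses of Theorem~\ref{sharp}, with $E\in I$. Constants may now depend on the model, including $m$, but not on $z$. Tightness refers to the family of all $z\in I+i(0,1]$.

Put $s=\max\{K+1-\delta,2\sqrt K\}$, and let $r$ be the larger root of $Kr^2-(s+\ve)r+1=0$. Since $2\sqrt K<s+\ve<K+1$, we have $K^{-1/2}<r<1$. With $\beta=12(K+1)^2$, choose $\alpha\in(1,2)$ and then $q\ge2$ so that
\begin{equation}\label{expo}
K^{\alpha-1}r^{\alpha/2}<1,\qquad Kr^{q/2}\le e^{-2\beta},\qquad\frac2{1+\alpha}+\frac1q<1 .
\end{equation}
These choices depend only on $K,\delta,\ve$.

\subsection{Decaying solutions and the typical scale}

Along a nonbacktracking path $x_0,x_1,\dots$ define matrices by
\[
\Phi_0=0,\qquad\Phi_1=1,\qquad K\Phi_{n+1}=(E-U(x_n))\Phi_n-\Phi_{n-1},
\]
and write $\Phi(x_0,x_n)=\Phi_n$.

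\begin{lemma}\label{lem-Phi}
$\hn{\Phi_n}_q\le Cr^n$.
\end{lemma}

\begin{proof}
Let $p_0=0$, $p_1=1$ and $Kp_{n+1}(t)=tp_n(t)-p_{n-1}(t)$. These are Chebyshev polynomials of the second kind, rescaled to $[-2\sqrt K,2\sqrt K]$. Hence $\|p_n(E-A)\|\le p_n(s)$. Variation of constants gives
\[
\Phi_n=p_n(E-A)-\frac\lb K\sum_{k=1}^{n-1}p_{n-k}(E-A)V(x_k)\Phi_k .
\]
As $\Phi_k$ is independent of $V(x_k)$, we get $\hn{\Phi_n}_q\le p_n(s)+\frac\ve K\sum_kp_{n-k}(s)\hn{\Phi_k}_q$. The numbers $p_n(s+\ve)$ satisfy this relation with equality. So $\hn{\Phi_n}_q\le p_n(s+\ve)\le Cr^n$.
\end{proof}

Split $\RR^m$ orthogonally into minimal nonrandom subspaces that are almost surely invariant under $U(0)$. Then $H$ splits accordingly, and the summands inherit Lemma~\ref{lem-Phi} and $\E\|U(0)\|^q<\infty$. Nothing else will be used. So we may assume that there is no proper nonzero invariant subspace.

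\begin{lemma}\label{lem-scale}
There is a nonrandom $\kappa=\kappa(z)\ge c\sqrt\eta$ such that $f(x):=\|\rho_x\|^{1/2}/\kappa$ is tight and $\E\|\rho_0\|^{q/2}\le C\kappa^{-q}$.
\end{lemma}

\begin{proof}
For fixed $m$, $B\preceq B'$ means that $\PP(B\le tB')\to1$ uniformly. Let $\kappa^2$ be a median of $\|Z\|$. Since $Z\asymp Z'$, both $\|Z\|/\kappa^2$ and its reciprocal are tight. By \eqref{har}, $f$ is tight and $\eta\le C\kappa^2$.

Suppose that $\kappa^2\|Z^{-1}\|$ is not tight. Then, along some convergent sequence of $z$, $Z/\kappa^2$ converges in distribution to a matrix $Z_\infty$ that is almost surely nonzero and is singular with positive probability. Passing to the limit in $Z\asymp Z'$, two independent copies of $Z_\infty$ have the same kernel, so the kernel is nonrandom. By the last relation in \eqref{har} it is almost surely invariant under $U(0)$. This is a contradiction. As $Y_1\ge Y_1:Y_2$, we conclude that $\kappa\|Y^{-1/2}\|$ is tight.

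Let $b<\infty$ be the $L^q$ norm of $\|S^{-1/2}\|$. By \eqref{Yinv} and independence, the $L^q$ norm of $\|Y^{-1/2}\|$ is at most $C_2b$. For two children $y,y'$ of $x$,
\[
\|S_x^{-1/2}\|\le t/\kappa+\one\{\kappa\|Y_y^{-1/2}\|>t\}\,\|Y_{y'}^{-1/2}\| .
\]
Choose $t$ so that this event has probability at most $(2C_2)^{-q}$. Then $b\le t/\kappa+b/2$, and \eqref{GY} finishes the proof.
\end{proof}

\subsection{Sparse sets of resonances}

A \emph{factor set} is a random subset of $\B$ obtained from i.i.d.\ variables at the vertices by a measurable map commuting with all automorphisms. Its density is the probability that it contains $0$. We use the edge-vertex inequality of Backhausz and Szegedy \cite{BS1}: if $\xi$ is the indicator of a factor set and $x,y$ are neighbors, the Shannon entropies satisfy
\begin{equation}\label{ev}
\tfrac{K+1}2\,\mathsf H(\xi_x,\xi_y)\ge K\,\mathsf H(\xi_x).
\end{equation}
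It is known to force sparse factor sets to have mean degree at most about two; compare \cite{R}.

A \emph{branch} at $x$ is a component $\Tt$ of $\B\setminus\{x\}$, and $\Tt_n$ denotes the set of its $K^{n-1}$ vertices at distance $n$ from $x$. Equivariant choices among finitely many options are made with auxiliary i.i.d.\ uniform labels at the vertices.

\begin{lemma}\label{comb}
Let $n\ge1$, and let $\Ss$ be a factor set of density $\theta\le e^{-\beta n}$. One can equivariantly choose a branch $\Tt^x$ at each $x\in\Ss$ so that, for each $j\le n+1$, the sets $\Tt^x_j$ are pairwise disjoint.
\end{lemma}

\begin{proof}
Put $R=2n+2$ and $k=K+1$. Let $\Ss_0=\Ss$. Let $\Ss_{i+1}$ consist of those $x\in\Ss_i$ for which every branch at $x$ contains a point of $\Ss_i$ within distance $R$ of $x$.

Suppose that $\Ss_\infty=\bigcap_i\Ss_i$ has density $\theta_\infty>0$. Each of its points can be joined, in each branch, to another of its points by a path of length at most $R$. Choose such paths equivariantly. Their union is a factor set $\mathcal F$, of density $\theta'\le kR\theta_\infty$ by mass transport. Every point of $\mathcal F$ has at least two neighbors in $\mathcal F$, and the points of $\Ss_\infty$ have at least three. So, for neighbors $x,y$, the number $\pi=\PP(y\in\mathcal F\mid x\in\mathcal F)$ satisfies $k\pi\ge2+1/(kR)$.

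On the other hand, \eqref{ev} bounds the mutual information of $\xi_x$ and $\xi_y$ by $\frac2k\mathsf H(\xi_x)$. Therefore
\[
\theta'\big(\pi\log(1/\theta')-\log2\big)\le\tfrac2k\,\theta'\big(\log(1/\theta')+1\big).
\]
Hence $\log(1/\theta')\le2k^2R$. This gives $\theta\ge\theta'/(kR)>e^{-3k^2R}\ge e^{-\beta n}$, a contradiction.

So almost surely every $x\in\Ss$ lies in some $\Ss_i\setminus\Ss_{i+1}$. Choose for $\Tt^x$ a branch with no point of $\Ss_i$ within distance $R$. Suppose $y\in\Tt^x_j\cap\Tt^{x'}_j$ with $x'\neq x$. By symmetry we may assume $x'\in\Ss_i$. Since $d(x',y)=d(x,y)$, the point $x'$ lies in $\Tt^x$, within distance $2j\le R$ of $x$. This is impossible.
\end{proof}

\begin{prop}\label{tail}
$\PP(f(0)\ge t)\le Ct^{-\alpha}$ for all $t>0$.
\end{prop}

\begin{proof}
Call $x$ \emph{$n$-regular} if $\|\Phi(x,y)\|\le r^{d(x,y)-n/2}$ whenever $d(x,y)\le n+1$. By Lemma~\ref{lem-Phi} and \eqref{expo}, this fails with probability at most $CK^nr^{qn/2}\le Ce^{-2\beta n}$.

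Let $x$ be $n$-regular, let $\Tt$ be a branch at $x$, and put $\phi=\sum_{j\le n}\sum_{y\in\Tt_j}\delta_y\Phi(x,y)$. Then $\|\phi\|\le K^{2n}$. Moreover, $(H-E)\phi-\delta_x$ is supported on $\Tt_n\cup\Tt_{n+1}$, where its values have norm at most $Kr^{n/2}$. Applying $X$ and using \eqref{X}, we get
\begin{equation}\label{spread}
f(x)\le CK^{2n}+Kr^{n/2}\sum_{y\in\Tt_n\cup\Tt_{n+1}}f(y).
\end{equation}

Let $\theta(t)=\PP(f(0)\ge t)$ and $B=\sup_tt^\alpha\theta(t)$, which is finite because $\eta>0$. Given a small $\theta_0$, tightness provides $t_0\ge1$ with $\theta(t_0)\le\theta_0$ for all $z$. Consider $t\ge t_0$ with $\theta=\theta(t)\ge t^{-\alpha}$, and put $n=\lfloor\beta^{-1}\log(1/\theta)\rfloor$. If $\theta_0$ is small enough, then $n$ is large and $n$-regularity fails with probability at most $\theta/2$. Also $CK^{2n}\le\frac12e^{\beta n/2}\le t/2$.

Apply Lemma~\ref{comb} to $\Ss=\{f\ge t\}$. For $n$-regular $x\in\Ss$ and $\Tt=\Tt^x$, the sum in \eqref{spread} is at least $T=t\,r^{-n/2}/(2K)$. The terms smaller than $t_1=T/(4K^n)$ contribute at most $T/2$. Each $y$ occurs for at most two points $x$, so mass transport gives
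\[
\frac\theta2\cdot\frac T2\le2\,\E\big(f(0)\one\{f(0)\ge t_1\}\big)\le CBt_1^{1-\alpha}.
\]
Thus $t^\alpha\theta\le CB(K^{\alpha-1}r^{\alpha/2})^n\le B/2$, if $\theta_0$ is small enough. For all other $t$ we have $t^\alpha\theta(t)\le t_0^\alpha$. Hence $B\le t_0^\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{green}(ii)]
Write $\|\rho_0\|=f(0)\cdot\kappa\|\rho_0\|^{1/2}$. The first factor is bounded in $L^{(1+\alpha)/2}$ by Proposition~\ref{tail}, and the second in $L^q$ by Lemma~\ref{lem-scale}. Now use H\"older's inequality and \eqref{expo}.
\end{proof}

\section{The Anderson model at all energies}\label{sec-and}

We work in the setting of Theorem~\ref{green}(iii). Constants may depend on $K,d_0,v_0,c_0$. Except in \eqref{hyp} and Lemma~\ref{block}, they may also depend on $\lb$ and on a length $\ell$ chosen below. They never depend on $\G$ or $z$.

For a random operator $F$ on $\CC^m$ or $\CC^{2m}$ we write $\|F\|_p=(\E\tau|F|^p)^{1/p}$, always with $\tau=\frac1m\Tr$, and $\|F\|_\infty$ for the essential supremum of its norm. All constructions below commute with the automorphisms of $\G$. Consequently the $m\times m$ blocks of all expectations have constant diagonal. If a nonrandom $m\times m$ matrix $B$ has constant diagonal, then
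\begin{equation}\label{flat}
\E\,VBV=\tau(B)\,1 .
\end{equation}

\subsection{Moving sources along the tree}

We attach an independent uniform label to each vertex of $\B$, in addition to its potential. For a directed edge $e=(x,y)$, with tail $x$ and head $y$, let $\B_e$ be the branch at $x$ containing $y$. Let $\delta_e(u,v)=\delta_xu+\delta_yv$ and $\iota u=(u,0)$. We write $e\to_je'$ if $e$ and $e'$ are the first and last edges of a nonbacktracking path with $j+1$ edges. Given either of them, there are $K^j$ choices for the other.

A \emph{field} is a family $F(e)$ of bounded random Hermitian $2m\times2m$ matrices, equivariant under the automorphisms of $\B$ and of $\G$. It is \emph{adapted} if $F(e)$ does not depend on the variables in $\B_e$. Let $\Pp F(e)$ be the average of $F(e)$ over these variables.

A \emph{rule of length $\ell$} is an equivariant family of random $2m\times2m$ matrices $M_{e'e}$, $e\to_\ell e'$, which depend only on the variables in the finite set $\Lambda_e=\B_e\setminus\bigcup_{e\to_\ell e'}\B_{e'}$ and satisfy
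\begin{equation}\label{rule}
\delta_e=\sum_{e\to_\ell e'}\delta_{e'}M_{e'e}+(H-\zeta)\phi_e .
\end{equation}
Here $\zeta$ is $E$ or $z$, $\phi_e$ maps $\CC^{2m}$ to $\ell^2(\Lambda_e,\CC^m)$, and $M_{e'e}$ and $\phi_e$ are bounded by a constant. Rules are built by iterating the identity
\begin{equation}\label{step}
\delta_e(u,v)=\sum_{e\to_1e'}\delta_{e'}\big(T_y(u,v)+\iota b_{e'}\big)+(H-\zeta)\delta_yu,\quad
T_y=\begin{pmatrix}\frac{\zeta-U(y)}K&\frac1K\\-1&0\end{pmatrix},
\end{equation}
where $e=(x,y)$ and the $b_{e'}\in\CC^m$ are arbitrary vectors with sum zero.

The first lemma is a form of the decay of correlations for factors of i.i.d.\ processes; see \cite{BGHV}.

\begin{lemma}\label{var}
If $F$ is a field with $\E F=0$, then
\[
\Big\|\sum_{e:\,e\to_je'}F(e)\Big\|_2\le C(K)(j+1)K^{j/2}\|F\|_2 .
\]
\end{lemma}

\begin{proof}
Let $F(e)=\sum_\Lambda F_\Lambda(e)$ be the orthogonal (Hoeffding) expansion, over nonempty finite sets $\Lambda\subset\B$. Put
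\[
a(x,u)^2=\sum_{e\text{ with tail }x}\ \sum_{\Lambda\ni u}|\Lambda|^{-1}\|F_\Lambda(e)\|_2^2 .
\]
This depends only on $d(x,u)$, and $\sum_ua(x,u)^2=(K+1)\|F\|_2^2$. Let $x'$ be the tail of $e'$, and let $\Delta_j$ be summation over spheres of radius $j$. By orthogonality and Minkowski's inequality, the square of the norm in question is at most
\[
\sum_u\Big(\sum_{d(x,x')=j}a(x,u)\Big)^2=\|\Delta_j\,a(x',\cdot)\|_{\ell^2}^2,
\]
since radial kernels commute. Finally, for $j\ge1$, $\Delta_j=K^{j/2}(\mathsf U_j-K^{-1}\mathsf U_{j-2})(\Delta/2\sqrt K)$, with Chebyshev polynomials $\mathsf U_j$ of the second kind. So $\|\Delta_j\|\le2(j+1)K^{j/2}$.
\end{proof}

The next rule spreads any source over all channels.

\begin{lemma}\label{mix}
There is a rule $R$ of length $4$, with $\zeta=z$, such that
\[
\E\,R_{e'e}BR_{e'e}^*+\E\,R_{e'e}^*BR_{e'e}\le C\tau(B)
\]
for every nonrandom $B\ge0$ whose blocks have constant diagonal.
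\end{lemma}

\begin{proof}
Let $e=(x_0,x_1)$. We compute modulo terms $(H-z)\phi$. Two steps of \eqref{step} with $b=0$ turn $\delta_e$ into a sum of terms $\delta_yB_2$ and $\delta_yV(y)B_2$. Here $d(x_0,y)\in\{2,3\}$, and $B_2$ does not involve $V(y)$. In the terms of the first kind substitute
\[
\delta_y=\delta_y(1-V(y)^2)-\lb^{-1}\Big(\delta_y(A-z)+\sum_{d(y',y)=1}\delta_{y'}\Big)V(y)+\lb^{-1}(H-z)\delta_yV(y).
\]
Every term now has the form $\delta_{y'}B_1\xi B_2$, with $y'\in\B_e$ and $\xi\in\{V(y),1-V(y)^2\}$. Divide it equally among the outward edges with tail $y'$ and head different from $y$. Then move it to the last level by \eqref{step} with $b=0$. This does not involve $V(y)$.

Thus $R_{e'e}$ is a sum of boundedly many products $B_1\xi B_2$. The matrix $\xi$ is diagonal with centered i.i.d.\ entries, and is independent of $(B_1,B_2)$. The blocks of $B_1,B_2$ are polynomials of bounded degree in $A$ and the other potentials, so their rows and columns have bounded $\ell^1$ norms. All entries of $B$ have modulus at most $\tau(B)$. Averaging $\xi B_2BB_2^*\xi$ over $\xi$ leaves only its diagonal, which is therefore at most $C\tau(B)$. The same holds for $\xi B_1^*BB_1\xi$, and the Cauchy--Schwarz inequality finishes the proof.
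\end{proof}

Now take $\zeta=E$ and write $T_y=T+\lb\hat V_y$, where $\hat V_y=-K^{-1}\iota V(y)\iota^*$. Let $r=K^{-1/3}$, so that $s_0=Kr+r^{-1}$. Let $P=\one_{[-s_0,s_0]}(A-E)$, so that $\tau(P)\ge c_0$.

The matrix $T$ splits into $2\times2$ blocks, one for each eigenvalue $t$ of $E-A$, with characteristic equation $K\mu^2-t\mu+1=0$. If $|t|\le s_0$, both roots have modulus at most $r$. Otherwise one has modulus greater than $r$, and the other less than $K^{-2/3}$. Let $P_u$ be the spectral projection of $T$ for $|\mu|>r$, let $P_s=1-P_u$, and let $\Uu=\ran P_u$. Inspection of the blocks, whose eigenvectors are $(\mu,-1)$, gives
\begin{equation}\label{hyp}
\|T^nP_s\|\le Cr^n,\quad\|T^{-n}P_u\|\le Cr^{-n},\quad P_u\iota P=0,\quad P_u\iota\iota^*P_u^*\ge c\ \text{ on }\Uu .
\end{equation}
Put $W=P_s+\lb P_u$. The next lemma uses the random potential to cancel the rapidly growing directions $\Uu$.

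\begin{lemma}\label{block}
There are $a>0$ and $b\ge1$ with the following property. For all large $\ell$ and $0<|\lb|\le\lb_0(\ell)$, there is a rule $M$ of length $\ell$ with $W^{-1}M_{e'e}W=M^0_{e'e}+M^1_{e'e}$. Both terms are equivariant and depend only on the variables in $\Lambda_e$. With
\[
\Ll^iF(e')=\sum_{e:\,e\to_\ell e'}M^i_{e'e}F(e)(M^i_{e'e})^*,
\]
we have, for $i=0,1$ and every field $F$,
\begin{gather}
K^\ell\|M^i_{e'e}\|^2\le e^{b\ell},\qquad K^\ell\,\E\,M^1_{e'e}(M^1_{e'e})^*\le e^{-\ell^2},\label{b1}\\
\|\Ll^0F-\E\Ll^0F\|_2\le e^{-a\ell}\|F\|_2 .\label{b2}
\end{gather}
\end{lemma}

\begin{proof}
In \eqref{step} take $b_{e'}=\beta_{e'}+\lb\gamma_{e'}$, where $\beta_{e'}\in\ran P$, and both $\beta$ and $\gamma$ sum to zero over the successors of each edge. Write the vector on an edge as $W(f+h)=f+\lb h$, with $f\in\ran P_s$ and $h\in\Uu$. Up to terms carrying a factor $\lb$, a step $e'\to_1e''$ reads
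\begin{equation}\label{lim}
f_{e''}=Tf_{e'}+\iota\beta_{e''},\qquad h_{e''}=Th_{e'}+P_u\hat V_{e'}f_{e'}+P_u\iota\gamma_{e''},
\end{equation}
where $\hat V_{e'}$ is taken at the head of $e'$. We choose $\beta,\gamma$ for \eqref{lim} as linear functions of the initial vector $f_e+h_e$, which we take of norm one. They will be independent of $\lb$ and bounded in terms of $\ell$. With the same $\beta,\gamma$, the exact recursion defines a rule $M$, and $W^{-1}MW$ differs in norm from the solution operator of \eqref{lim} by $O_\ell(\lb)$.

Let $\bar h$ be the average of $h$ over level $\ell$. It does not depend on $\gamma$:
\[
T^{-\ell}\bar h=h_e+\sum_{j<\ell}K^{-j}\sum_{e\to_je'}T^{-j-1}P_u\hat V_{e'}f_{e'} .
\]By \eqref{hyp}, $P_u\iota:\CC^m\to\Uu$ has a bounded right inverse, given by functions of $A$. Once $\beta$ is fixed, we can therefore choose $\gamma$ level by level so that the corresponding averages in sibling subtrees are equal. Then $h_{e'}=\bar h$ on all of level $\ell$.

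Let $k=\lceil\sqrt\ell\,\rceil$ and $n=K^{k-1}$. Order the edges of levels $k-1$ and $k$ by the labels of their heads, and condition on the labels. Put $\beta=\pm\beta_i$ on the first two successors $e_i^\pm$ of the $i$-th edge of level $k-1$, and $\beta=0$ elsewhere. Then
\begin{gather*}
\bar h=K^{-k}T^{\ell-k}\Big(h^{(0)}+\sum_{i=1}^nJ_i\beta_i\Big),\\
J_i=\sum_\pm\pm\sum_{j<\ell-k}K^{-j}\sum_{e_i^\pm\to_je'}T^{-j-1}P_u\hat V_{e'}T^j\iota P,
\end{gather*}
where $h^{(0)}\in\Uu$ does not depend on $\beta$. By \eqref{hyp}, $\|h^{(0)}\|\le C^k\ell$ and $\|J_i\|^2\le L:=C\ell^2$.

The $J_i$ are independent, and each is a sum of independent centered terms. Keeping one term with $j=0$ and using \eqref{flat} and \eqref{hyp}, we get $\E J_iJ_i^*\ge c$ on $\Uu$. Following Kaczmarz's method, define successively
\[
\beta_i=-L^{-1}J_i^*h^{(i-1)},\qquad h^{(i)}=h^{(i-1)}+J_i\beta_i=(1-L^{-1}J_iJ_i^*)h^{(i-1)} .
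\]
Then $\|\beta_i\|\le C^k\ell$ and $h^{(n)}=\Theta h^{(0)}$. Here $\Theta$ is a product of independent positive contractions of $\Uu$, and $\E\,\Theta\Theta^*\le(1-c/L)^n$.

Let $M^1_{e'e}$ map the initial vector to $\bar h$, and let $M^0_{e'e}$ be the remainder. Both have norm at most $C^\ell$ for small $\lb$. Using the nonrandom bound on $h^{(0)}$, we get
\[
\E\,M^1(M^1)^*\le C^\ell\exp\big(-cK^{\sqrt\ell}/\ell^2\big).
\]
This proves \eqref{b1} for large $\ell$.

If $e\to_ke_1\to_{\ell-k}e'$, then $M^0_{e'e}=T^{\ell-k}P_sB_{e_1e}+O_\ell(\lb)$, where $B_{e_1e}$ maps the initial vector to $f_{e_1}$. The field $F_1(e_1)=\sum_eB_{e_1e}F(e)B_{e_1e}^*$ satisfies $\|F_1\|_2\le C^{\sqrt\ell}\|F\|_2$. Lemma~\ref{var}, applied to $F_1-\E F_1$, bounds the left side of \eqref{b2} by
\[
\big(C^{\sqrt\ell}r^{2\ell}K^{\ell/2}+O_\ell(\lb)\big)\|F\|_2 .
\]
As $r^2K^{1/2}=K^{-1/6}$, we may take $a=\frac17\log K$.
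\end{proof}

\subsection{A reverse H\"older inequality}

Put $\kappa=\|\rho_0^{1/2}\|_{4/3}+\sqrt\eta$.

\begin{prop}\label{RH}
There are $\lb_0>0$ and $\alpha>4/3$ such that $\|\rho_0^{1/2}\|_\alpha\le C\kappa$ for $0<|\lb|\le\lb_0$.
\end{prop}

\begin{proof}
We use Lemma~\ref{block} with a sufficiently large $\ell$; the conditions imposed on $\ell$ below involve only $a$ and $b$. Then $\lb_0=\lb_0(\ell)$.

\emph{Step 1: a functional.} Let $\chi_e$ be multiplication by the indicator of $\B\setminus\B_e$. For fields $F\ge0$ put
\[
\Psi(F)=\|\chi_eX\delta_eWF(e)^{1/2}\|_1 .
\]
By H\"older's inequality and \eqref{X},
\begin{equation}\label{P1}
\Psi(F)\le C\kappa\|F\|_2^{1/2}.
\end{equation}
For any operator $B$, the row $(BF_1^{1/2},\dots,BF_n^{1/2})$ has the same trace norm as $B(\sum_jF_j)^{1/2}$. Hence $\Psi(F)\le\Psi(F_1)+\Psi(F_2)$ whenever $F\le F_1+F_2$. Also, passing to diagonal blocks does not increase the trace norm. So for mutually orthogonal projections $\chi_j$,
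\begin{equation}\label{pinch}
\sum_j\Tr|\chi_jBF_j^{1/2}|\le\Tr\Big|B\Big(\sum_jF_j\Big)^{1/2}\Big| .
\end{equation}

For fixed $e'$, the projections $\chi_e$ with $e\to_\ell e'$ are mutually orthogonal and dominated by $\chi_{e'}$. Insert \eqref{rule} into $\Psi(F)$ and use the triangle inequality and \eqref{X}. By invariance, the sum over $e'$ with $e$ fixed has the same expectation as the sum over $e$ with $e'$ fixed. Applying \eqref{pinch} to the latter, we obtain
\[
\Psi(F)\le\Psi(\Ll^0F)+\Psi(\Ll^1F)+C\kappa\|F\|_1^{1/2}.
\]
In the same way $\Psi(F)\le\Psi(\Ll^RF)+C\kappa\|F\|_1^{1/2}$, where $\Ll^R$ is defined with the matrices $W^{-1}R_{e'e}W$.

All three maps preserve positivity and adaptedness, and $\Ll^0,\Ll^1$ have norm at most $e^{b\ell}$ for every $\|\cdot\|_p$. For a word $\omega\in\{0,1\}^n$ put $\Ll^\omega=\Ll^{\omega_n}\cdots\Ll^{\omega_1}$ and $t=n\ell$. For large $\ell$ we have $2^n\le e^{at/8}$, so iteration gives
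\begin{equation}\label{P2}
\Psi(F)\le e^{at/8}\Big(\max_\omega\Psi(\Ll^\omega F)+C\kappa e^{bt/2}\|F\|_1^{1/2}\Big).
\end{equation}

Put $\gamma=a/(2a+2b)$. Call $\omega$ \emph{heavy} if it has more than $\gamma n$ ones, and \emph{light} otherwise. Along a path the matrices $M^{\omega_j}$ are independent. So for heavy words \eqref{b1} gives $\|\Ll^\omega F\|_1\le2e^{bt-\gamma\ell t}\|F\|_\infty$, and therefore
\begin{equation}\label{heavy}
\|\Ll^\omega F\|_2\le2e^{bt-\gamma\ell t/2}\|F\|_\infty .
\end{equation}
With $\epsilon_0=e^{-a\ell}$ and $\epsilon_1=e^{b\ell}$, light words satisfy $\prod_j\epsilon_{\omega_j}\le e^{-at/2}$. For all fields,
\begin{equation}\label{eps}
\|\Ll^iF-\E\Ll^iF\|_2\le\epsilon_i\|F\|_2 .
\end{equation}

In the next two steps $F\ge0$, $\|F\|_\infty\le1$ and $\|F\|_1\le\theta\le1$. In particular $\|F\|_2\le\theta^{1/2}$.

\emph{Step 2: adapted fields.} Let $F$ be adapted. Put $F_0=\Ll^RF$ and $F_j=\Ll^{\omega_j}F_{j-1}$. An adapted field is independent of the matrices applied to it next. Hence Lemma~\ref{mix} gives $\E F_0\le C\theta$ as a matrix inequality, and then $\E F_j\le Ce^{b\ell j}\theta$. By \eqref{eps},
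\[
\|F_j\|_2\le\epsilon_{\omega_j}\|F_{j-1}\|_2+Ce^{b\ell j}\theta .
\]
Using this for light words and \eqref{heavy} for heavy ones, we get for every word
\[
\|F_n\|_2\le C\big(e^{-at/2}\theta^{1/2}+e^{2bt}\theta+e^{bt-\gamma\ell t/2}\big).
\]
Choose $t$ within $\ell$ of $(a+4b)^{-1}\log(1/\theta)$. Then the first two terms are comparable. For large $\ell$ the third is at most a constant times the first. By \eqref{P1} and \eqref{P2},
\begin{equation}\label{adapted}
\Psi(F)\le C\kappa e^{-at/8}\theta^{1/4}\le C\kappa\,\theta^{1/4+\vartheta},\qquad\vartheta=\frac a{8(a+4b)}.
\end{equation}

\emph{Step 3: general fields.} Since $\Ll^i$ preserves adaptedness, $(1-\Pp)\Ll^i=(1-\Pp)\Ll^i(1-\Pp)$. Nonrandom fields are adapted, so \eqref{eps} gives $\|(1-\Pp)\Ll^\omega F\|_2\le e^{-at/2}\theta^{1/2}$ for light words.

For such words use $\Ll^\omega F\le\Pp\Ll^\omega F+|(1-\Pp)\Ll^\omega F|$, and apply \eqref{adapted} to $e^{-bt}\Pp\Ll^\omega F$. For heavy words use \eqref{heavy}. With \eqref{P1} and \eqref{P2} this yields
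\[
\Psi(F)\le C\kappa e^{at/8}\big(e^{bt/2}\theta^{1/4+\vartheta}+e^{-at/4}\theta^{1/4}+e^{bt/2-\gamma\ell t/4}\big).
\]
This time choose $t$ within $\ell$ of $4\vartheta(a+2b)^{-1}\log(1/\theta)$. As before, for large $\ell$,
\begin{equation}\label{general}
\Psi(F)\le C\kappa\,\theta^{1/4+\vartheta'},\qquad\vartheta'=\frac{a\vartheta}{2(a+2b)} .
\end{equation}

\emph{Step 4: conclusion.} For $u>0$ let $\Pi_x=\one_{[u^2,\infty)}(\rho_x)$ and $\theta=\E\tau\Pi_x$. For $e=(x,y)$ put $F(e)=W^{-1}\iota\Pi_x\iota^*(W^{-1})^*$. Then \eqref{general} applies to $F/C$, and $\Psi(F)=\|\chi_eX\delta_x\Pi_x\|_1$. Two distinct edges with tail $x$ satisfy $\chi_{e_1}+\chi_{e_2}\ge1$. Hence
\[
u\theta\le\|X\delta_x\Pi_x\|_1\le2\Psi(F)\le C\kappa\,\theta^{1/4+\vartheta'}.
\]
So $\theta\le(C\kappa/u)^{1/(3/4-\vartheta')}$, and any $\alpha$ strictly between $4/3$ and $1/(3/4-\vartheta')$ will do.
\end{proof}

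\subsection{The lower bound on the imaginary part}

\begin{prop}\label{lower}
For $0<|\lb|\le\lb_0$ we have $\|\E Y^{-1}\|\le C\kappa^{-2}$.
\end{prop}

\begin{proof}
Proposition~\ref{RH} and the Paley--Zygmund inequality give $\E\tau\one_{[\kappa^2/16,\infty)}(\rho_0+\eta)\ge c$. Since $\rho_0+\eta\preceq Z$, there is $c_1>0$ such that $\Pi=\one_{[c_1\kappa^2,\infty)}(Z)$ satisfies $\E\tau\Pi\ge c_1$. For $\mu>0$ put
\[
\Pi'=\one_{[0,\mu\kappa^2)}(Z'),\qquad B=\Pi'(U(0)-E)\Pi(U(0)-E)\Pi' .
\]
By the last relation in \eqref{har}, the expected proportion of eigenvalues of $B$ above $t\mu/c_1$ tends to zero as $t\to\infty$, uniformly in $\mu$, $z$ and $\G$. Since $B$ is bounded, $\E\tau B\to0$ uniformly as $\mu\to0$. On the other hand, independence and \eqref{flat} give $\E\tau B\ge\lb^2c_1\,\E\tau\Pi'$. As $Y_1\ge Y_1:Y_2$, we conclude that
\[
\epsilon(\mu):=\E\tau\one_{[0,\mu\kappa^2)}(Y)\to0\quad\text{uniformly as }\mu\to0 .
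\]

Let $y,y'$ be two children of $x\neq0$, and let $\Pi_y=\one_{[0,\mu\kappa^2)}(Y_y)$. Then $\tau S_x^{-1}\le\tau(Y_y^{-1}(1-\Pi_y))+\tau(Y_{y'}^{-1}\Pi_y)$. By independence,
\begin{equation}\label{trS}
\E\tau S^{-1}\le(\mu\kappa^2)^{-1}+\epsilon(\mu)\|\E Y^{-1}\| .
\end{equation}

It remains to bound the norm by the trace. For an edge $e=(x,y)$ pointing away from the root, let $\mathsf Q_e$ be the matrix of the quadratic form $\|Y_y^{-1/2}(\Gamma_yv-u)\|^2$ in $(u,v)$. Its diagonal blocks are $Y_y^{-1}$ and $S_y^{-1}$. This form equals
\[
\min\big\{\|\xi\|^2:\ \delta_e(u,v)=(H-z)\phi+\sqrt\eta\,\xi,\quad\phi,\xi\in\ell^2(\B_e,\CC^m)\big\}.
\]
Indeed, the constraint says that $\Gamma_yv-u=L\xi$, where $L=\sqrt\eta\,\delta_y^*(H|_{\B_e}-z)^{-1}$, and $LL^*=Y_y$.

The branches $\B_{e'}$ with $e\to_4e'$ are disjoint. So \eqref{rule} implies $\mathsf Q_e\le\sum_{e'}R_{e'e}^*\mathsf Q_{e'}R_{e'e}$. Here $\mathsf Q_{e'}$ is independent of $R_{e'e}$. By Lemma~\ref{mix} and \eqref{Yinv},
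\[
\|\E Y^{-1}\|\le C\big(\E\tau Y^{-1}+\E\tau S^{-1}\big)\le C\,\E\tau S^{-1}<\infty .
\]
Combine this with \eqref{trS} for small $\mu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{green}(iii)]
By \eqref{GY}, independence and Proposition~\ref{lower}, $\E\tau\rho_0^2\le\E\tau(Y_1^{-1}Y_2^{-1})\le C\kappa^{-4}$. Let $\frac1p=\frac1\alpha+\frac14<1$. Then Proposition~\ref{RH} gives
\[
\|\rho_0\|_p\le\|\rho_0^{1/2}\|_\alpha\,\|\rho_0^{1/2}\|_4\le C .\qedhere
\]
\end{proof}

\section{Proofs of the main theorems}\label{sec-proofs}

We use the $L^p$ form of Klein's criterion \cite{K}. Let $\mu_\omega$ be a random probability measure with Stieltjes transform $F_\omega$, and let $J$ be a bounded open set. Suppose that for some $p>1$
\[
\sup_{E\in J,\ 0<\eta\le1}\E\,(\im F_\omega(E+i\eta))^p<\infty .
\]
By Fatou's lemma, almost surely $\pi^{-1}\im F_\omega(\cdot+i\eta)$ is bounded in $L^p(J)$ along a sequence $\eta\downarrow0$. A weak limit point is then a density for $\mu_\omega$ on $J$. We apply this to the spectral measures of the countably many standard basis vectors.

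\begin{proof}[Proof of Theorems~\ref{main} and~\ref{sharp}]
Use Theorem~\ref{green}(i), respectively (ii), with a slightly smaller $\delta$. The bounds then hold on a neighborhood of $I$, and the criterion excludes singular spectrum there.

In the setting of Theorem~\ref{main}, the second bound in (i) and Fatou's lemma show that almost surely $\im\langle v,G(0,0;E+i0)v\rangle>0$ for almost every $E\in I$. Hence $I\subset\sigma(H_\lb)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{whole}]
If $\lb=0$ or the distribution is a point mass, the claim holds because $\Delta$ is purely absolutely continuous. Otherwise shift and rescale, so that the distribution has mean $0$ and variance $1$.

Let $\epsilon=(s_0-2\sqrt K)/3>0$, and let $J$ be the open $\epsilon$-neighborhood of $\sigma(\Delta)+\sigma(A)$. For small $\lb$ we have $\sigma(H_\lb)\subset J$. Cover $\sigma(A)$ by finitely many intervals $(a_i-\epsilon,a_i+\epsilon)$ with $a_i\in\sigma(A)$. For every $E\in J$, the interval $[E-s_0,E+s_0]$ contains one of them. By transitivity, each of them has positive mass, say at least $2c_0$, for the spectral measure of $A$ at a vertex.

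By residual finiteness there are finite Cayley graphs $\G_n$ whose balls of radius $n$ are isomorphic to those of $\G$. Their normalized eigenvalue distributions converge weakly to this spectral measure. So for large $n$, Theorem~\ref{green}(iii) applies to $\G_n$ and all $E\in J$, with constants independent of $n$. By Jensen's inequality and transitivity, every diagonal entry satisfies
\[
\E(\im G_{jj})^p\le\E\tau(\im G)^p\le C .
\]
For fixed $z$ the left side converges as $n\to\infty$ to the corresponding quantity for $\G$, by polynomial approximation of the resolvent. The criterion now applies on $J$.

For the tori, the eigenvalues of $A$ are $2\sum_{i=1}^d\cos(2\pi k_i/N)$. Within distance $\epsilon$ of any one of them there are at least $c(\epsilon,d)N^d$ eigenvalues, counted with multiplicity. So $c_0$, and with it $\lb_0$, can be chosen independent of $N$.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor1} and~\ref{cor2}]
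For Corollary~\ref{cor1} we may assume $a<b$. Replace $A$ by the scalar $(a+b)/2$, and regard the rest of $A+\lb V$ as the potential, of norm at most $\ve=(b-a)/2$. The spectrum then lies at distance at least $\delta=(\sqrt K-1)^2-\ve>\ve$ from the endpoints of $J_{A,K}$, and Theorem~\ref{sharp} applies. For Corollary~\ref{cor2}, apply Theorem~\ref{sharp} with the bound $\hn V_q\le\sqrt{qm}$, which follows from orthogonal invariance.
\end{proof}

\end{document}
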